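# Submodular function minimization with $n^{3/2+o(1)}$ queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that finds an exact minimizer of any submodular function $f:2^{[n]}\to\{-M,\dots,M\}$ with $n^{3/2+o(1)}$ evaluation queries, provided $\log M=n^{o(1)}$. No subquadratic bound was known, even for polynomially bounded functions. The same bound follows for nontrivial symmetric submodular minimization, and for minimum $s$–$t$ cut in weighted directed graphs with cut queries.

## 1. Introduction

How many evaluations are needed for submodular function minimization (SFM)? Graur, Pollner, Ramaswamy and Weinberg [1] highlighted the gap between linear lower bounds and quadratic upper bounds, and proved a deterministic lower bound of $2n$. The best previous results are as follows.

- **Lower bounds.** Deterministic algorithms need $\Omega(n\log n)$ queries (Chakrabarty, Graur, Jiang and Sidford [2]). For randomized algorithms the known bound is $\Omega(n)$.
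- **Upper bounds.** For integer values bounded by $M$, $O(n^2\log nM)$ queries suffice (Lee, Sidford and Wong [3]). For arbitrary values, $O(n^2\log n)$ queries suffice (Jiang [4]), and Ene and Nguyen [5] recently achieved this in polynomial time.
- **Small ranges.** Axelrod, Liu and Sidford [6], improving on [7], use $\tilde O(nM^2)$ queries. This is subquadratic only when $M\ll\sqrt n$.

We break the quadratic barrier with only polylogarithmic dependence on $M$.

**Theorem 1.** For all integers $n,M\ge2$ and $D\ge1$, there is a randomized algorithm that finds, with probability at least $2/3$, an exact minimizer of any submodular $f:2^{[n]}\to\{-M,\dots,M\}$, using at most
$$n^{3/2+O(1/D)}\,(\log_2 nM)^{O(D)}$$
evaluation queries. The implied constants are absolute. If $\log M=n^{o(1)}$, letting $D$ grow slowly gives $n^{3/2+o(1)}$.

As in [1], we count only queries. Our proof uses the minimax theorem and does not give a polynomial running time.

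**Corollary 2.** Suppose all values and weights in (a)–(c) are integers of absolute value $2^{n^{o(1)}}$. Then randomized algorithms achieve the following.

(a) A minimum $s$–$t$ cut of a weighted directed graph can be found with $n^{3/2+o(1)}$ cut queries.

(b) A symmetric submodular function can be minimized over $S\notin\{\emptyset,[n]\}$ with $n^{3/2+o(1)}$ queries.

(c) Any submodular function can be minimized over $S\notin\{\emptyset,[n]\}$ with $n^{5/2+o(1)}$ queries.

(d) A submodular $f:2^{[n]}\to[-1,1]$ can be minimized to additive error $\tau\ge 2^{-n^{o(1)}}$ with $n^{3/2+o(1)}$ queries.

For (a), subquadratic bounds were known for unweighted graphs (see [8]). An $O(n^{2-c})$ bound for weighted graphs is posed as an open problem in [9]. The previous bounds for (b) and (c) were $\tilde O(n^2)$ and $\tilde O(n^3)$.

*Proof of Corollary 2.* Part (a) is an instance of Theorem 1. For (b), isolating cuts [10, 11] give a randomized reduction to SFM on restrictions and contractions whose ground sets have total size $\tilde O(n)$. For (c), minimize over sets containing $i$ but not $i+1 \pmod n$, for each $i$. In both cases, amplify success by repetition. For (d), minimize $\lfloor (n^2+1)f(S)/\tau\rfloor+|S|(n-|S|)$. This function is submodular, because rounding changes a second difference by less than $2$ and the last term contributes $-2$. ∎

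**Outline.** By minimax, we may assume a prior on the function and its minimizer $v$. The posterior mean $\mu$ of $v$ is then a martingale. Section 4 shows that whenever $\mu$ is expensive under the Lovász extension, a few queries move it noticeably, and that these moves accumulate. So after $n^{1+o(1)}$ queries, $\mu$ has either become cheap or grown substantially.

Section 5 uses cheap vectors to refine a hierarchy of partitions until it describes $v$ well. A random linear functional ensures that each refinement makes about an $n^{-1/2}$ fraction of the remaining progress.

Several ingredients have precedents. Lemma 4 is inspired by Razborov's bound on submodular complexity measures [12]. Sampling monotone differences of subgradients comes from [7, 6]. A random starting correlation followed by rescaling appears in Dunagan and Vempala [13]. Bayesian analysis followed by minimax is used for bandit convex optimization in [14].

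## 2. Setup

Let $V$ have $n$ elements, including two terminals $s,s'$. Let $f:2^V\to\{0,\dots,M\}$ be submodular with $f(\emptyset)=f(V)=0$, and let $1\le\Delta\le M$. A **target** is the indicator vector $v$ of a set that contains $s$, omits $s'$, and has value at most $\Delta$.

**Theorem 3.** If a target exists, then within the query bound of Theorem 1 one can find, with probability at least $2/3$, a set $S\notin\{\emptyset,V\}$ with $f(S)\le9\Delta$.

*Proof of Theorem 1 from Theorem 3.* Let $f_1$ be $18$ times the input function. Maintain an integer $b\le\min f_1$, initially $-18M$, and a set $S_0$. Let $G=f_1(S_0)-b$.

While $G\ge18$, put $\Delta=\lfloor G/18\rfloor$. On $V=[n]\cup\{s,s'\}$ define
$$f(S)=f_1(S\cap[n])-f_1(\emptyset)+(f_1(\emptyset)-b)\mathbf 1_{s\in S}+(b-f_1([n]))\mathbf 1_{s'\in S}+200M\,\mathrm{out}(S).$$
Here $\mathrm{out}(S)$ counts the arcs leaving $S$ among $i\to s$ and $s'\to i$, for $i\in[n]$.

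The function $f$ is submodular, is bounded by $O(nM)$, and vanishes on $\emptyset$ and $V$. It equals $f_1-b$ on sets containing $s$ but not $s'$, and it exceeds $G$ on all remaining sets.

Apply Theorem 3, amplified by repetition. If it returns a set, updating $S_0$ at least halves $G$. Otherwise, with high probability no target exists, and we increase $b$ by $\Delta$. After $O(\log M)$ steps we have $G<18$, so $S_0$ is optimal. ∎

The rest of the paper proves Theorem 3. Enlarging $M$, assume that $M\ge n$ and that $M$ exceeds an absolute constant. Put $\Lambda=\lceil\log_2M\rceil$. A quantity is **known** if it is determined by the queries, answers and coin tosses so far. Write $f(Y\mid S)=f(S\cup Y)-f(S)$.

**The Lovász extension.** Let $F(x)=\int_{\mathbb R}f(\{i:x_i>\theta\})\,d\theta$. We use the following standard facts. The function $F$ is nonnegative, convex, positively homogeneous (hence subadditive), and invariant under adding constants. Moreover,
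$$F(x\vee y)+F(x\wedge y)\le F(x)+F(y),\qquad \mathbb E_\theta F(\lfloor x+\theta\rfloor)=F(x),\tag{1}$$
where the scalar $\theta$ is uniform in $[0,1]$.

The *greedy vector* $g$ of an ordering of $V$ has entries $g_i=f(\{i\}\mid\text{predecessors of }i)$. It satisfies $\langle g,x\rangle\le F(x)$, with equality if the ordering sorts $x$ decreasingly. We write $g(x)$ for the greedy vector of that ordering, with ties broken by a fixed order on $V$. The sum of a greedy vector over an interval of its ordering costs two queries.

**Keys and partitions.** Let $r_{\min}$ be the largest power of two that is at most $1/(2nM)$. Put $\mathcal R=\{r_{\min},2r_{\min},4r_{\min},\dots,1\}$ and $\mathcal R^+=\mathcal R\cup\{2\}$.

A **key** is a vector $\kappa\in\mathbb Z^V$ together with a scale $r(\kappa)\in\mathcal R$. For a list $\mathcal K$ of keys, possibly with repetitions, define
$$\mathrm{cost}(\mathcal K)=\sum_\kappa r(\kappa)F(\kappa),\qquad H(\mathcal K)=\sum_\kappa r(\kappa)\kappa .$$
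Let $P_r$ be the partition of $V$ in which two elements share a cell exactly when all keys of scale at least $r$ agree on them. Thus $P_2=\{V\}$. Let $\Pi_r$ be the operator that averages over the cells of $P_r$. Call $\mathcal K$ **separating** if $P_{r_{\min}}$ consists of singletons.

Finally, $\mathrm{Box}(\mathcal K)$ is the set of vectors $\text{constant}+\sum_{r\in\mathcal R}z_r$, where $z_r$ is constant on the cells of $P_r$ and $\|z_r\|_\infty\le r$. It is convex and symmetric, and it grows when keys are added.

## 3. Four lemmas

### Cheap keys give a cheap box

**Lemma 4.** For every $z\in\mathrm{Box}(\mathcal K)$, we have $F(H(\mathcal K)+z/4)\le4\,\mathrm{cost}(\mathcal K)$.

*Proof.* Let $h$ be an integer vector that is constant on the cells of a partition $P$. Put $A(h,P)=\mathbb E F(h+\mathbf 1_U)$, where $U$ is a uniformly random union of cells.

Let $h'=h+\kappa$ for an integer vector $\kappa$, and let $P'$ refine $P$ by the values of $\kappa$. We have
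$$F(h'+\mathbf 1_U)=\sum_{a\in\mathbb Z}f\big(\{h'>a\}\cup(U\cap\{h'=a\})\big).$$
For each $a$, a cell of $P$ meets $\{h'=a\}$ in at most one cell of $P'$. So each summand has the same distribution whether $U$ is drawn from $P$ or from $P'$. Hence
$$A(h',P')\le A(h,P)+F(\kappa).$$

Let $h_r$ be the sum of the keys of scale at least $r$. Induction gives $A(h_r,P_r)\le\sum_{r(\kappa)\ge r}F(\kappa)$.

By (1), $U\mapsto F(h_r+\mathbf 1_U)$ is a nonnegative submodular function of the set of cells. The maximum of such a function is at most four times its mean (Feige, Mirrokni and Vondrák [15]). Convexity therefore gives $F(h_r+z_r/(2r))\le4A(h_r,P_r)$. Now apply subadditivity to
$$H(\mathcal K)+\frac14\sum_r z_r=\frac{r_{\min}}2h_{r_{\min}}+\sum_r\frac r2\Big(h_r+\frac{z_r}{2r}\Big).\qquad∎$$

### Values under sparse changes

**Lemma 5.** Suppose $x,x'$ differ in at most $d\ge1$ coordinates, and let $0<\zeta<1$. Then $O(d\Lambda^2/\zeta)$ queries determine $F(x')-F(x)$ to within $\zeta(F(x)+F(x'))$, deterministically.

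*Proof.* By (1), we may pass through $x\vee x'$ and assume $x\le x'$. The line splits into $O(d)$ intervals of thresholds $\theta$ on which $A=\{x'>\theta\}\setminus\{x>\theta\}$ is constant.

On each interval, the integrand $f(A\mid\{x>\theta\})$ is monotone, integer-valued and bounded by $M$ in absolute value. Round its nonzero magnitudes down to powers of $1+\zeta$, and find the $O(\Lambda/\zeta)$ breakpoints by binary search. The integral of its absolute value is at most $F(x)+F(x')$, which gives the error bound. ∎

### Subgradients under sparse changes

A **piece** of scale $r$ is a vector $\delta$, possibly unknown, with three properties.

- It is supported on a known set, its *domain*, and $\sum_j\delta_j$ is known.
- Any one entry can be computed with $O(1)$ queries.
- For a known number $w$, an experiment with $O(\Lambda)$ queries outputs each $j$ with probability $|\delta_j|/w$, and otherwise outputs nothing.

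The **weight** of the piece is $rw$. We can delete an element from the domain with $O(1)$ queries, by splitting off its entry as a known vector.

**Lemma 6.** Let $\mathcal K$ be separating, and let $X,X'$ agree outside a nonempty set $Z$. Suppose that, for known $\varepsilon,\Gamma>0$,
$$F(X+z)\le\Gamma\quad\text{and}\quad F(X'+z)\le\Gamma\qquad\text{for all }z\in\varepsilon\,\mathrm{Box}(\mathcal K).$$
Then we can write $g(X')-g(X)$ as a known vector plus pieces of total weight at most $\Lambda^{O(1)}\Gamma/\varepsilon$. Each piece of scale $r$ has its domain disjoint from $Z$ and inside one cell of $P_{2r}$. Each element lies in $O(\Lambda^2)$ domains.

One trial of the construction uses $|Z|\Lambda^{O(1)}$ queries and succeeds with probability at least $1/2$. Success is recognizable.

*Proof.* Passing through $X\vee X'$ and doubling $\Gamma$, assume $X\le X'$.

*Labels.* Give the cells of each $P_r$ distinct names of $\lceil\log_2n\rceil$ bits. Put
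$$h_*=|\mathcal R|(1+\lceil\log_2n\rceil),\qquad R=4h_*,\qquad \omega_r=\varepsilon r/R.$$
Choose $\theta$ uniformly in $[0,\omega_1]$, and let $b_r=\lfloor(X+\theta)/\omega_r\rfloor$.

We build a label for each element $i$ in $h_*$ steps. For $r=1,1/2,\dots,r_{\min}$, first append $b_r(i)$; this is a *bin step*. Then append, one at a time, the bits of the name of the $P_r$-cell of $i$; these are *bit steps*.

After step $h$, order $V$ by decreasing lexicographic label, then by decreasing $X$, then by the fixed order. Let $g_h$ be the greedy vector of this ordering, so $g_0=g(X)$. A bin step does not change the ordering.

Elements with equal labels form a *block*. For a block $A$, let $S_A$ be the union of the earlier blocks. Define
$$\nu_h=\sum_A\max_{Y\subseteq A}\big(-f(Y\mid S_A)\big)\ge0.$$
Since $g_h(V)=0$, we have $\sum_A|g_h(A)|\le2\nu_h$.

A bit step splits each old block $A$ into $A_1$ followed by $A_0$. Let $U$ be the set of elements whose new bit is $1$. Let $g_h^-$ be the greedy vector obtained by putting $A_0$ before $A_1$ in every block instead. Define
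$$I_h=\sum_A\big[f(A_1\mid S_A)+f(A_0\mid S_A)-f(A\mid S_A)\big]=g_h(U)+g_h^-(V\setminus U).$$
By submodularity, each entry of $g_{h-1}$ lies between the corresponding entries of $g_h$ and $g_h^-$. The difference $g_h-g_h^-$ is nonnegative on $U$ and nonpositive elsewhere, and its $\ell_1$-norm is $2I_h$.

*Bounding $\nu_h$ and $I_h$.* Let $\Gamma_1$ be the maximum of $\omega_rF(b_r+R\mathbf 1_U)$ over all $r$, where $U$ is empty, a bit set of scale $r$, or the complement of such a set. By (1) and the hypothesis, $\mathbb E\Gamma_1=O(h_*\Gamma)$.

For a step $h$ at scale $r$, put $\chi_h=\omega_r(\nu_h-\langle g_h,b_r\rangle)$. We claim that $\chi_h\le h\Gamma_1/h_*$.

At the first step, $f\ge0$ gives $\nu_1\le\sum_Af(S_A)\le F(b_1)=\langle g_1,b_1\rangle$. So $\chi_1\le0$.

At a later bin step, $b_r=2b_{2r}+\mathbf 1_Y$ for some set $Y$. Each block $A$ splits into $A\cap Y$ followed by $A\setminus Y$, so $\nu_h\le2\nu_{h-1}+g_h(Y)$. Hence $\chi_h\le\chi_{h-1}$.

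At a bit step, submodularity gives, for $Y_1\subseteq A_1$ and $Y_0\subseteq A_0$,
$$f(Y_1\mid S_A)+f(Y_0\mid S_A\cup A_1)\ge f(Y_1\cup Y_0\mid S_A)-I_A,$$
where $I_A$ is the summand of $I_h$ belonging to $A$. Thus $\nu_h\le\nu_{h-1}+I_h$.

Since $b_r$ is constant on the old blocks, it has the same inner product with $g_{h-1}$, $g_h$ and $g_h^-$. Test $g_h$ against $b_r+R\mathbf 1_U$, and $g_h^-$ against $b_r+R\mathbf 1_{V\setminus U}$. This gives
$$\omega_rI_h\le2(\Gamma_1+\chi_{h-1})/R\le\Gamma_1/h_*,$$
which proves the claim. In particular, $\omega_rI_h\le\Gamma_1$ and $\omega_r\nu_h\le2\Gamma_1$.

*The pieces.* Repeat the construction for $X'$ with the same $\theta$, marking its objects with primes. Put $d_h=g_h'-g_h$. Elements outside $Z$ keep their labels and their relative order, while elements of $Z$ can only move ahead of them. So $d_h\le0$ outside $Z$.

Call a label *dirty* if some element of $Z$ has it under $X$ or under $X'$, and *clean* otherwise. At most $2|Z|$ labels of each length are dirty.

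For each dirty label of length $h-1$, create a piece with the scale of step $h$. Its domain consists of the $j\notin Z$ having that label, and its entries are
$$\delta_j=d_{h-1}(j)-d_h(j)\,\mathbf 1[\text{the length-}h\text{ label of }j\text{ is dirty}].$$
The complete label of any $j\notin Z$ is clean, because $\mathcal K$ is separating. So the pieces telescope to $d_0$ outside $Z$. We query $d_0$ on $Z$ directly.

The domain conditions follow from the definition of the labels. The sums of the pieces are determined by totals over dirty blocks and by entries on $Z$. These cost $O(|Z|)$ queries per step.

We have the pointwise bound
$$|\delta_j|\le|g_h-g_h^-|_j+|g'_h-g_h'^-|_j-d_h(j)\,\mathbf 1[\text{the length-}h\text{ label of }j\text{ is clean}],$$
where the first two terms are omitted at bin steps. Each of the three contributions is nonnegative and has prefix sums computable with $O(1)$ queries. For the first two, this holds along $A_1$ and $A_0$. For the third, it holds along each maximal run of clean labels between dirty ones.

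There are $O(|Z|)$ such sequences per step, and we compute their totals. Binary search then samples from the upper bound, and rejection gives the required experiment.

The total weight at step $h$ is at most
$$2r(I_h+I_h'+\nu_h+\nu_h')=O\big(R(\Gamma_1+\Gamma_1')/\varepsilon\big).$$
The weights are known, so Markov's inequality finishes the proof. ∎

### Martingale moves accumulate

Let $\varphi(a)=\sqrt{1+a^2}-1$. This function is even and convex, and it is within constant factors of $\min(a^2,|a|)$. It satisfies $\varphi(a)\le|a|$ and $\varphi(a+b)\le2\varphi(a)+2\varphi(b)$. For a vector, write $\varphi(x)=\sum_i\varphi(x_i)$. The *oscillation* of a vector on a set is its maximum there minus its minimum there.

**Lemma 7.** Let $x^1,\dots,x^{B+1}$ be a martingale in $[-M^3,M^3]^V$ with filtration $(\mathcal F_b)$. Let $P^1,\dots,P^B$ be successively finer partitions, with averaging operators $\Pi^b$, where $P^b$ is $\mathcal F_{b+1}$-measurable. Let $\mathcal B$ be the set of $b$ such that $x^b$ has oscillation at most $2$ on every cell of $P^b$. Then
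$$\mathbb E\sum_{b\in\mathcal B}\varphi\big((I-\Pi^b)(x^{b+1}-x^b)\big)\le O(\Lambda^2)\,\mathbb E\varphi(x^{B+1}).$$

*Proof.* Write $x_{ij}=x_i-x_j$ and $x_i^*=\max_b|x_i^b|$. By Jensen's inequality, a cell $C$ of $P^b$ contributes at most
$$\frac1{|C|}\sum_{i,j\in C}\varphi(x_{ij}^{b+1}-x_{ij}^b).$$

Fix a power of two $\lambda$, and consider only cells with size in $[\lambda,2\lambda)$. Let $b_{ij}$ be the first index at which $i,j$ share such a cell. Each $i$ has fewer than $2\lambda$ partners $j$ with $b_{ij}<\infty$, since all of them lie in the first such cell containing $i$.

The term of the pair $i,j$ at $b=b_{ij}$ is $O(\varphi(x_i^*)+\varphi(x_j^*))$. For its later terms, consider
$$\varphi(a+d)-\varphi(a)-\varphi'(a)d.$$
This is always nonnegative, and it is $\Omega(\varphi(d))$ when $|a|\le2$. Take $a=x^b_{ij}$ and $d=x^{b+1}_{ij}-x^b_{ij}$, and sum over all $b>b_{ij}$. The linear terms have mean zero, because $\{b_{ij}<b\}\in\mathcal F_b$. The other terms telescope.

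So the expected sum of the later terms with $b\in\mathcal B$ is $O\big(\mathbb E[\mathbf 1_{b_{ij}<\infty}\,\varphi(x_{ij}^{B+1})]\big)$. Summing over pairs and over $\lambda$ bounds the left side of the lemma by $O(\Lambda)\,\mathbb E\varphi(x^*)$.

Put $Y=|x_i^{B+1}|$. Doob's inequality in its truncated form gives $\Pr(x_i^*>a)\le(2/a)\,\mathbb E[Y\mathbf 1_{Y>a/2}]$. Integrating against $\varphi'(a)\,da$ yields
$$\mathbb E\varphi(x_i^*)\le2\,\mathbb E[Y\operatorname{arsinh}(2Y)]\le O(\Lambda)\,\mathbb E\varphi(Y).\qquad∎$$

## 4. Making the posterior mean cheap

Fix a separating key list $\mathcal K_0$. Using its partitions, define the seminorm
$$\|x\|=\sum_{r\in\mathcal R^+}\frac{\|(I-\Pi_r)x\|_1}{r}.$$
Call $(f,v)$ **admissible** if $f$ is as in Section 2, $v$ is a target for $f$, and $\mathrm{cost}(\mathcal K_0)\le1$ under $f$. There are finitely many admissible pairs. Given a prior on them, $\mu$ denotes the conditional expectation of $v$ given the entire history so far.

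**Proposition 8.** Fix a prior on admissible pairs, $0<t\le1/\Delta$, and $T\ge n$. There is a procedure that either fails or returns a vector $c$ with
$$F(c)\le1,\qquad F(t\mu_{\rm end}+c)\le8,$$
where $\mu_{\rm end}$ is the final posterior mean. It satisfies
$$\Pr(\text{fail})\le t\,\mathbb E\|\mu_{\rm end}\|/T.$$
With probability at least $1-M^{-20}$, it makes at most $T^{1+O(1/D)}\Lambda^{O(D)}$ queries.

The procedure is a recursion of depth $D$ and branching factor $B$, with $B$ chosen in §4.6. We write $O^*(\cdot)$ to hide factors $(B\Lambda^D)^{O(1)}$ with an absolute exponent.

### 4.1 Certificates and states

Put $\eta=1/(10\Lambda)$ and $Q=10\Lambda^2+1$, and let $t_k=t(1-\eta)^{Q-k}$ for $k\ge0$. For $1\le q\le Q$, a **certificate of level $q$** for $x\in[0,1]^V$ is a vector $c$ such that
$$F(c)\le1,\qquad F(t_kx+c)\le8\cdot2^{(k-q)_+}\quad\text{for all }k\ge0.$$
Our goal is a certificate of level $Q$ for the current $\mu$.

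Since $t_1\le1/M$, every $c$ with $F(c)\le1$ is a certificate of level $1$. In general it suffices to check $F(c)\le 1$ and the indices $q\le k\le q+2\Lambda$. Smaller $k$ follow by convexity, and for larger $k$ we have $t_kM\le2^{k-q}$.

A **snapshot** is a family of $K=Q|\mathcal R|$ keys $\kappa_{k,r}$, for $0\le k<Q$ and $r\in\mathcal R$, where $\kappa_{k,r}$ has scale $r$. Set
$$J=DB+1,\qquad C_*=1+200(D+1)JK,\qquad \varepsilon_l=\frac{\eta^{D+1-l}}{4C_*},$$
$$\gamma=\frac{\eta\,\varepsilon_0}{16(D+1)},\qquad W=\frac{20(D+1)}\eta .$$

A **state** $\sigma$ of height $l\in\{0,\dots,D\}$ consists of the following.

- A level $q$ with $1\le q<Q$.
- An earlier value $m$ of the posterior mean, and an approximation $y$ of $m$.
- A vector $a$.
- A sequence of at most $1+(D-l)B$ snapshots.

Pad the sequence to length $J$ by repeating its last snapshot. The state's key list $\mathcal K$ consists of $\mathcal K_0$ and these $J$ snapshots. When discussing a state, $P_r$, $\Pi_r$ and $\mathrm{Box}$ refer to $\mathcal K$. Define its **center** $c$ and its points $X_k$ by
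$$c=a+\varepsilon_lH(\mathcal K),\qquad X_k=t_ky+c.$$

We maintain three invariants, for every $f$ consistent with the history.

**(S1)** $F(a)\le1-\eta^{D+1-l}$, and $F(t_km+a)\le16\cdot2^{(k-q)_+}$ for all $k$.

**(S2)** $t_q(m-y)\in(D-l)\gamma\,\mathrm{Box}$.

**(S3)** Each snapshot key has cost at most $200(D+1-l)$. The last snapshot satisfies $\|\kappa_{k,r}-X_k/r\|_\infty\le4(D+1-l)$ for all $k\le q$ and all $r$.

Call $k$ **relevant** if $k\le q+2\Lambda+2$. For such $k$ we have $t_k\le2t_q$. Since $\mathrm{cost}(\mathcal K)\le C_*$, Lemma 4, (S1) and (S2) give
$$F(c+z)\le1\qquad\text{for } z\in\tfrac{\varepsilon_0}4\mathrm{Box},\tag{2}$$
$$F(X_k+z)\le17\cdot2^{(k-q)_+}\qquad\text{for relevant }k\text{ and } z\in\tfrac{\varepsilon_0}8\mathrm{Box}.\tag{3}$$

We also have
$$t_qm\text{ has oscillation at most }Wr\text{ on each cell of }P_r,\quad\text{for }r\in\mathcal R^+.\tag{4}$$
For $r=2$ this is trivial. For $r\le1$, apply (S3) to $X_q-X_{q-1}=\eta t_qy$. Then use (S2) and the fact that a vector in $\mathrm{Box}$ oscillates by at most $2r$ on a cell of $P_r$.

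Define the **mass** of a vector $x$ relative to $\sigma$ by
$$\Phi_\sigma(x)=\sum_{r\in\mathcal R^+}\varphi\Big(\frac{t_q(I-\Pi_r)x}{Wr}\Big).$$
Vectors of small mass are nearly sparse. Write $x=\text{constant}+\sum_{r\in\mathcal R}z_r$ with $z_r=(\Pi_r-\Pi_{2r})x$. Let $\mathrm{sp}(x)$ be the sum of the $z_r$ after zeroing every entry with $t_q|z_r(i)|\le\gamma r$. An element with a surviving entry contributes at least $\varphi(\gamma/(4W))$ to the mass. Hence
$$t_q(x-\mathrm{sp}(x))\in\gamma\,\mathrm{Box},\qquad |\operatorname{supp}\mathrm{sp}(x)|\le\frac{\Phi_\sigma(x)}{\varphi(\gamma/(4W))}.\tag{5}$$

### 4.2 The recursion

The procedure $\mathrm{Run}(\sigma)$ either fails or returns a certificate of level $q+1$ for the posterior mean at the moment of return. It uses thresholds $T_0,\dots,T_D$, fixed below. Height $0$ is treated in §4.4.

At height $l\ge1$, set $\hat c=c$ and $q'=1$, and repeat the following $B$ times.

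1. If $\Phi_\sigma(\mu-m)\ge T_l$, fail.
2. Build a child state $\sigma'$ of height $l-1$ and level $q'$, with
$$m'=\mu,\qquad y'=y+\mathrm{sp}(\mu-m),\qquad a'=(1-\eta)\hat c+\eta a.$$
Its snapshot sequence consists of that of $\sigma$, then the new snapshots of the earlier children of this call, then one new snapshot (§4.3).
3. Call $\mathrm{Run}(\sigma')$. If it fails, reset $\hat c=c$ and $q'=1$. Otherwise let $\hat c$ be its output and increase $q'$ by one. If now $q'=q+1$, return $\hat c$.

If all $B$ iterations finish without a return, fail.

At the start of step 2, $\hat c$ is a certificate of level $q'\le q$ for $\mu$. So the child satisfies (S1), because
$$t_km'+a'=(1-\eta)(t_{k+1}m'+\hat c)+\eta a.$$
By (5) it satisfies (S2), even with the parent's smaller box. Every returned certificate will be the center of a state of height $0$.

### 4.3 Building states by sparse changes

During a call $\mathrm{Run}(\sigma)$, let $Z$ be the union of the supports of all vectors $\mathrm{sp}(\cdot)$ computed so far, including those in subcalls. We maintain one more invariant.

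**(S4)** Outside $Z$, every state built during the call agrees with $\sigma$ in $y$, in its center, and in each position of its padded key list.

In particular, $\hat c=c$ outside $Z$.

**The new snapshot.** Let $\kappa^\circ$ be the last snapshot of $\sigma$, and put $\rho=4(D+1-l)$. For $k>q'$, copy $\kappa^\circ_{k,r}$. The remaining keys must approximate points that depend on those same keys, so we construct them from coarse scales to fine scales.

Let $\mathcal K^-$ be the child's list without these remaining keys, and put $\bar a=a'+\varepsilon_{l-1}H(\mathcal K^-)$. The list $\mathcal K^-$ contains a copy of every key of $\sigma$. So the proof of (3) gives
$$F(t_ky'+\bar a)\le17\qquad\text{for } k\le q'.$$
Let $\beta$ be $\varepsilon_{l-1}$ times the multiplicity of the new snapshot in the padded list. Then $\beta K\le1/(800(D+1))$.

For $r=1,1/2,\dots,r_{\min}$, let $c^r$ solve the linear equation
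$$c^r=\bar a+\beta\sum_{k\le q'}\Big(\sum_{r'>r}r'\kappa_{k,r'}+\sum_{r'\le r}(t_ky'+c^r)\Big),\tag{6}$$
where $r'$ ranges over $\mathcal R$. For each $k\le q'$, put $x=t_ky'+c^r$, draw a fresh uniform $\theta\in[0,1]$, and set
$$u=\lfloor x/r+\theta\rfloor,\qquad \kappa_{k,r}=\big(\kappa^\circ_{k,r}\vee(u-\rho-2)\big)\wedge(u+\rho+2).$$
The child's center is $c^{r_{\min}/2}$. We check accuracy, sparsity and cost.

*Accuracy.* We have $\|\kappa_{k,r}-x/r\|_\infty\le\rho+3$. Subtracting consecutive instances of (6) gives
$$\|c^{r/2}-c^r\|_\infty\le2\beta K(\rho+3)r\le r/2.$$
So the final center is within $r$ of $c^r$. The approximation bound in (S3) therefore holds with $\rho+4$, as required.

*Sparsity.* Outside $Z$, invariant (S4) gives
$$\bar a+\beta\sum_{k\le q'}\sum_r r\kappa^\circ_{k,r}=(1-\eta)c+\eta\big(a+\varepsilon_lH(\mathcal K)\big)=c.$$
Fix $i\notin Z$, and suppose the coarser new keys agree with $\kappa^\circ$ at $i$. Subtract this identity from (6) and use the parent's (S3). This gives $|c^r_i-c_i|\le2\beta K\rho r\le r$.

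Therefore $|\kappa^\circ_{k,r}(i)-u_i|\le\rho+2$, and the new key also agrees with $\kappa^\circ$ at $i$. By induction over the scales, all keys and the center are unchanged outside $Z$. This proves (S4).

*Cost.* Solving (6) shows that
$$\alpha x=\bar t\,y'+\bar a+\beta\sum_{k'\le q'}\sum_{r'>r}r'\kappa_{k',r'},$$
where $1-\beta K\le\alpha\le1$ and $\bar t$ is a convex combination of $t_0,\dots,t_{q'}$. Using the cost bound for the coarser keys, we get $F(x)\le18$.

By (1), with probability at least $1/2$ we have $rF(u)\le36$. In that case $rF(\kappa_{k,r})\le rF(\kappa^\circ_{k,r})+72$.

The two keys differ only on $Z$. Estimate their cost difference by Lemma 5 with $\zeta=1/(1000(D+1))$, and redraw $\theta$ until the estimate is at most $100$. Each trial is accepted with probability at least $1/2$, and an accepted key raises the cost by at most $200$. This completes (S3).

**Top states.** Given a certificate $\hat c$ of level $q$ for $\mu$, we build a state of height $D$ with $m=y=\mu$, $a=(1-\eta)\hat c$, and one snapshot. Its keys with $k>q$ are zero. For the others, use (6) with $\kappa_{k,r}=u$, redrawing until exact evaluation shows $rF(u)\le36$. The same arguments prove (S1)–(S3).

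**Stored data.** For each relevant $k$, a state stores two things.

- An estimate of $F(X_k)$ with error at most $2^{(k-q)_+}/4$.
- An expression for $g(X_k)$ as a known vector plus pieces of total weight $O^*(2^{(k-q)_+})$. Each piece of scale $r$ has its domain inside one cell of $P_{2r}$.

A top state computes both exactly. A child updates its parent's data as follows, using (3) and the fact that levels never increase down the recursion.

For the estimate, it applies Lemma 5 with $\zeta=1/(136D)$. The errors add over at most $D$ generations, which gives the stated bound.

For the subgradient, it deletes $Z$ from the inherited pieces. It then applies Lemma 6 with the parent's keys, $\varepsilon=\varepsilon_0/8$ and $\Gamma=17\cdot2^{(k-q')_+}$. The domain condition persists, because the parent's and child's partitions coincide outside $Z$. Each element lies in $O(D\Lambda^2)$ domains.

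Thus, apart from retries, building a child costs $O^*(1+|Z|)$ queries, and building a top state costs $O^*(n)$.

### 4.4 Height zero

We will choose $T_0\le\varphi(\gamma/(4W))$. If $\Phi_\sigma(\mu-m)\ge T_0$, the call fails at once. Otherwise (5) and (S2) give
$$t_q(\mu-y)\in(D+1)\gamma\,\mathrm{Box}.$$
Inspect the stored estimates of $F(X_{q+2+i})$ for $0\le i\le2\Lambda$.

**Case 1: each estimate is at most $6\cdot2^i$.** Return $c$. For $k=q+1+i$ we have
$$t_k\mu+c=(1-\eta)X_{k+1}+\eta\big(c+t_k(\mu-y)/\eta\big).$$
By (2), its $F$-value is at most $7\cdot2^i+1$. So $c$ is a certificate of level $q+1$. No query was made, so $\mu$ has not changed.

**Case 2: some estimate exceeds $6\cdot2^i$.** Put $k=q+2+i$ and $g=g(X_k)$. Every consistent pair $(f,v)$ has $F(X_k)\ge5\cdot2^i$. By (2) and $t_k\Delta\le2$,
$$t_k\langle g,\mu-v\rangle=F(X_k)-\langle g,c+t_k(y-\mu)\rangle-t_k\langle g,v\rangle\ge5\cdot2^i-3.$$
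Hence $\langle g,\mu-v\rangle\ge2^i/t_q$.

A known vector contributes zero to $\mathbb E\langle g,\mu-v\rangle$. A piece $\delta$ of scale $r$ has a known sum and lies within one cell of $P_{2r}$, so $\mathbb E\langle\delta,\Pi_{2r}(\mu-v)\rangle=0$ as well. Therefore
$$\sum_\delta\mathbb E\big\langle\delta,(I-\Pi_{2r})(\mu-v)\big\rangle\ge2^i/t_q .$$

Choose one piece with probability proportional to its weight, and run its experiment. If it outputs $j$, compute $\delta_j$. Then fail.

Let $\mathcal W=O^*(2^i)$ be the total weight. Counting an empty output as zero, we have
$$\mathbb E\Big[\operatorname{sign}(\delta_j)\,\frac{((I-\Pi_{2r})(\mu-v))_j}{r}\Big]\ge\frac{2^i}{t_q\mathcal W}.$$
The piece, the index and the sign are all observed. So we may replace $v$ in this expectation by the new posterior mean $\mu^+$. Jensen's inequality then gives $\mathbb E\Phi_\sigma(\mu^+-\mu)\ge1/O^*(1)$.

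By convexity, $\Phi_\sigma(\mu-m)\le\mathbb E\Phi_\sigma(\mu^+-m)$. Consequently
$$\mathbb E\Phi_\sigma(\mu^+-m)\ge\tfrac14\,\mathbb E\Phi_\sigma(\mu^+-\mu)\ge1/O^*(1).$$
Fix $T_0=1/O^*(1)$ no larger than this bound or $\varphi(\gamma/(4W))$.

### 4.5 Failure forces movement

Assume $B\ge2Q$. Set $T_l=T_{l-1}B/(C_0\Lambda^6)$, where $C_0$ is a sufficiently large absolute constant.

**Lemma 9.** Condition on the history at the start of a call $\mathrm{Run}(\sigma)$ of height $l$, and let $\mu^+$ be the posterior mean when it ends. Then
$$\mathbb E\Phi_\sigma(\mu^+-m)\ge\tfrac12T_l\Pr(\text{the call fails}).$$

*Proof.* Section 4.4 proves the case $l=0$. Let $l\ge1$.

Let $m_b$ be the posterior mean at the start of iteration $b$, frozen once the call ends, so that $m_{B+1}=\mu^+$. Let $\sigma_b$ be the child built in iteration $b$. Fix $r\in\mathcal R^+$ and $q'\le q$, and consider the martingale
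$$x^b=\frac{t_{q'}(I-\Pi_r)(m_b-m)}{Wr},$$
where $\Pi_r$ belongs to $\sigma$.

Let $P^b$ be the scale-$r$ partition of $\sigma_b$, also frozen once the call ends. These partitions refine that of $\sigma$ and become successively finer. Each is known by the start of the next iteration.

If $\sigma_b$ has level $q'$, then (4), applied to both $\sigma$ and $\sigma_b$, shows that $x^b$ oscillates by at most $2$ on each cell of $P^b$. Apply Lemma 7, and sum over $r$ and over the $O(\Lambda^2)$ values of $q'$. This gives
$$\mathbb E\sum_b\Phi_{\sigma_b}(m_{b+1}-m_b)\le O(\Lambda^4)\,\mathbb E\Phi_\sigma(\mu^+-m).$$

By induction, the left side is at least $T_{l-1}/2$ times the expected number of failing children. If the call exhausts its $B$ iterations, at least $\lfloor B/Q\rfloor$ children fail, since $q<Q$ consecutive successes would end it. For large $C_0$ we obtain
$$\mathbb E\Phi_\sigma(\mu^+-m)\ge T_l\Pr(\text{failure by exhaustion}).$$
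The same inequality for failure in step 1 is immediate. Average the two. ∎

### 4.6 Proof of Proposition 8

Start from the level-$1$ certificate $0$. For $q=1,\dots,Q-1$, build a top state from the current certificate and run it. Fail if any of these calls fails. Otherwise we obtain a certificate of level $Q$, which is the required output.

Every state's partitions refine those of $\mathcal K_0$. Hence $\Phi_\sigma(x)\le2t\|x\|/W\le t\|x\|$. Since $\|\mu\|$ is a submartingale, Lemma 9 gives
$$\Pr(\text{fail})\le4Qt\,\mathbb E\|\mu_{\rm end}\|/T_D .$$

We have $T_D\ge B^{D-C}\Lambda^{-CD}$ for an absolute constant $C$. Increasing $D$ by a constant, assume $D\ge2C$. Then
$$B=\lceil T^{1/(D-C)}\rceil\,\Lambda^{C'}$$
ensures $T_D\ge4QT$ and $B\ge 2Q$, for a large absolute integer $C'$.

It remains to count queries. Let $z_l$ bound $|Z|$ in a call of height $l$. Since $T_l\le B^l$, step 1 and (5) give
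$$z_0=0,\qquad z_l\le B\big(z_{l-1}+O^*(B^l)\big).$$
Thus $z_l=O^*(B^l)$. At most $QB^{D-l+1}$ states of height $l-1$ are built. So the total cost, apart from retries, is
$$O^*(B^D+n)=T^{1+O(1/D)}\Lambda^{O(D)}.$$
Each trial succeeds with conditional probability at least $1/2$. By a union bound, with probability at least $1-M^{-20}$ no retry loop needs more than $O^*(1)$ trials. ∎

## 5. Proof of Theorem 3

We now grow the list $\mathcal K_0$. In this section, $P_r$, $\Pi_r$ and $\|\cdot\|$ refer to its current value. Initially it consists of the $n$ singleton indicators at scale $r_{\min}$. It is then separating and has cost at most $1/2$.

### 5.1 Two potentials

The first potential controls the cost:
$$\mathcal E=\sum_{r\in\mathcal R}\sum_{C\in P_r}|C|\ln|C|\ \le\ n|\mathcal R|\ln n.$$
When two new keys are proposed, we compute their total cost with $O(n)$ queries. We **accept** them only if
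$$\text{their cost}\ \le\ \frac{\text{the resulting decrease of }\mathcal E}{2n|\mathcal R|\ln n}.\tag{7}$$
So $\mathrm{cost}(\mathcal K_0)\le1$ at all times.

The second potential measures progress toward a fixed target $v$. Let $a_C$ be the number of elements of $C$ on which $v$ takes its less frequent value in $C$. Define
$$\Psi=\sum_{r\in\mathcal R^+}\frac1r\sum_{C\in P_r}a_C\ln(e|C|).$$
Then $\|v\|/2\le\Psi\le\ln(en)\|v\|$ and $\Psi\le M^5$. Refinement never increases $\Psi$.

Suppose a refinement of $P_r$ at least halves the cell of each element of a set $Y$. Then
$$\mathcal E\text{ drops by at least }|Y|\ln2,\qquad \Psi\text{ drops by at least }\frac1{3r}\sum_{i\in Y}|v_i-(\Pi_rv)_i|.\tag{8}$$

The first claim is clear. For the second, fix a cell $C$ with minority set $A$. Its term in $\Psi$ drops by at least $r^{-1}\sum_{i\in A}\ln(|C|/|C_i|)$, where $C_i$ is the new cell of $i$.

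Each logarithm is at least $(\ln2)\max\big(\mathbf 1_{i\in Y},\,|Y\cap C|/|C|\big)$, because a new cell larger than $|C|/2$ is disjoint from $Y$. So the drop is at least
$$\frac{\ln 2}{2r}\Big(|A\cap Y|+\frac{|A|\,|Y\cap C|}{|C|}\Big).$$
Now use $|v_i-(\Pi_rv)_i|\le\mathbf 1_{i\in A}+|A|/|C|$.

### 5.2 One refinement

Put $L=2000|\mathcal R|^3\ln n$.

**Lemma 10.** Let $\ell$ be a linear functional with $\ell(x)\le\|x\|$ for all $x$, and let $N_*\ge Ln\Delta$. There is a randomized procedure that makes $n^{1+O(1/D)}\Lambda^{O(D)}$ queries and proposes two keys. For **every** admissible $(f,v)$ with $\ell(v)\ge N_*$, the expected decrease of $\Psi$ under rule (7) is $\Omega(N_*/\Lambda^2)$.

*Proof.* There are finitely many such pairs, and the deterministic procedures within the query budget give finitely many payoff vectors. By the minimax theorem, it suffices to achieve the bound on average over an arbitrary prior on these pairs. Under such a prior we always have $N_*\le\|\mu\|\le M^4$.

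*Finding a large, cheap posterior mean.* A *round* starts with $N=\|\mu\|$. It applies Proposition 8 to the current posterior, with $t=Ln/N\le1/\Delta$ and $T=5Ln$. Let $N'$ be the final value of $\|\mu\|$. Call the round *good* if it succeeds and $N'\ge N/2$.

Condition on the start of a round, and put $\Theta(N)=N\ln N$. Since $\mathbb EN'\ge N$, we have
$$\mathbb E\Theta(N')-\Theta(N)\ge N\,\mathbb E\psi(N'/N)\ge0,\qquad\text{where }\psi(x)=x\ln x-x+1.$$

If $\mathbb E|N'-N|>N/10$, this increment is $\Omega(N)$. This follows from $\psi(x)\ge\psi(1+|x-1|)$ and Jensen's inequality.

Otherwise, the failure probability is at most $0.22$ and $\Pr(N'<N/2)\le0.2$. The round is then good with probability at least $1/2$. In both cases,
$$N\le2N\Pr(\text{good})+O(1)\big(\mathbb E\Theta(N')-\Theta(N)\big).\tag{9}$$

Consider $O(\Lambda)$ consecutive windows of $C_1\Lambda$ rounds each, where $C_1$ is a large constant. The quantity $\mathbb EN$ is nondecreasing and lies in $[1,M^4]$, so in some window it at most doubles. Sum (9) over that window and use $0\le\Theta(N)\le4\Lambda N$. This shows that some round satisfies
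$$\mathbb E[N\mathbf 1_{\rm good}]\ge N_*/4.$$
The index of this round depends only on the prior. Run through that round. If it is not good, propose two zero keys.

*Turning a good round into keys.* We now have $\|\mu\|\ge N/2$, $F(c)\le1$ and $F(t\mu+c)\le8$.

Let $d_{r,i}$ be the distance from $\mu_i$ to a fixed median of $\mu$ on the $P_r$-cell of $i$. Then $\sum_{r,i}d_{r,i}/r\ge\|\mu\|/2\ge N/4$. The terms with $r=2$ or $d_{r,i}\le r$ total at most $n|\mathcal R^+|\le N/8$. By pigeonhole, there are $r,p\in\mathcal R$ such that
$$Y=\{i:p<d_{r,i}\le2p\}\qquad\text{satisfies}\qquad \frac{|Y|p}{r}\ge\frac{N}{16|\mathcal R|^2}.\tag{10}$$

Draw $\theta$ uniformly from $[0,1]$, and propose the scale-$r$ keys
$$\Big\lfloor\frac{2c}{tp}+\theta\Big\rfloor\qquad\text{and}\qquad\Big\lfloor\frac{2(t\mu+c)}{tp}+\theta\Big\rfloor .$$
On each resulting cell, $\mu$ oscillates by less than $p$. So the new cell of any $i\in Y$ lies strictly on one side of the old median, and (8) applies.

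For every consistent $f$, the expected cost of the keys is at most $18r/(tp)$, by (1). By (10), with probability at least $1/2$ their cost is at most
$$\frac{36r}{tp}\le\frac{576|\mathcal R|^2|Y|}{Ln}\le\frac{|Y|\ln2}{2n|\mathcal R|\ln n}.$$
In that event they are accepted.

Next we claim that $d_{r,i}\le3\,\mathbb E|v_i-\bar v|$, where a bar denotes the average over the old cell of $i$ and the expectation is over the posterior. First, $|\mu_i-\bar\mu|\le\mathbb E|v_i-\bar v|$. Second, the distance from $\bar\mu$ to the median is at most
$$\operatorname{avg}_j|\mu_j-\bar\mu|\le\mathbb E[2\bar v(1-\bar v)]\le2\,\mathbb E|v_i-\bar v|.$$
This proves the claim.

By (8) and (10), the conditional expected decrease of $\Psi$ is at least $|Y|p/(18r)=\Omega(N/\Lambda^2)$. Averaging over the history gives $\Omega(N_*/\Lambda^2)$.

Finally, abort whenever a round exceeds its query bound. This has probability $O(\Lambda^2M^{-20})$. Since $\Psi\le M^5$, the loss in expected payoff is negligible. ∎

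### 5.3 The algorithm

Fix the input $f$ and one target $v$. Repeat the following step $\sqrt n\,\Lambda^{O(1)}$ times.

> Draw independent uniform vectors $\xi_r\in\{\pm1\}^V$ for $r\in\mathcal R^+$, and a uniform $j\in\{0,\dots,4\Lambda\}$. Apply Lemma 10 and rule (7) with
> $$\ell(x)=\sum_{r\in\mathcal R^+}\frac{\langle\xi_r,(I-\Pi_r)x\rangle}{r},\qquad N_*=2^jLn\Delta .$$

Clearly $\ell(x)\le\|x\|$. Put $d=n|\mathcal R^+|$. The variable $\ell(v)$ is a sum of $d$ random signs whose coefficients have $\ell_1$-norm $\|v\|$. By Cauchy–Schwarz, Paley–Zygmund and symmetry,
$$\Pr\Big(\ell(v)\ge\frac{\|v\|}{2\sqrt d}\Big)\ge\frac3{32}.$$

Let $\Psi_*=2\sqrt d\,Ln\Delta\ln(en)$. If $\Psi\ge\Psi_*$, then $\|v\|/(2\sqrt d)\ge Ln\Delta$. In that case, with probability $\Omega(1/\Lambda)$, the value $N_*$ lies between $\|v\|/(4\sqrt d)$ and $\|v\|/(2\sqrt d)$.

Thus, while $\Psi\ge\Psi_*$, each step reduces $\Psi$ in expectation by at least a $1/(\sqrt n\,\Lambda^{O(1)})$ fraction. Also, $\Psi$ never increases and starts at most $M^5$. After the prescribed number of steps, with probability at least $9/10$ we therefore have
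$$\|v\|\le2\Psi_*\le\Delta\,n^{3/2}\Lambda^{O(1)}.$$
These steps use $n^{3/2+O(1/D)}\Lambda^{O(D)}$ queries in total.

For the last step, consider any prior on the admissible pairs with $\|v\|\le2\Psi_*$. Apply Proposition 8 once, with $t=1/\Delta$ and $T=20\Psi_*/\Delta$. Since $\|\mu_{\rm end}\|\le2\Psi_*$, it succeeds within $n^{3/2+O(1/D)}\Lambda^{O(D)}$ queries with probability at least $9/10-M^{-20}$.

On success, the vectors $c$ and $x=\mu_{\rm end}/\Delta+c$ satisfy $F(c)+F(x)\le9$. Every target equals $1$ at $s$ and $0$ at $s'$, so the same holds for $\mu_{\rm end}$. Hence the oscillations of $c$ and $x$ on $V$ sum to at least $1/\Delta$.

By the integral formula for $F$, some level set $S\notin\{\emptyset,V\}$ of $c$ or $x$ has $f(S)\le9\Delta$. At most $2n$ further queries find it.

By minimax, a single randomized procedure has this success probability on every admissible pair with $\|v\|\le2\Psi_*$. We run that procedure. The overall success probability exceeds $2/3$, which proves Theorem 3 and hence Theorem 1. ∎

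## 6. Open questions

For polynomially bounded integer functions, the randomized query exponent of SFM now lies between $1$ and $3/2$. Its exact value remains open. It is also open whether a subquadratic bound can be achieved deterministically, in polynomial time, or with no dependence on $M$.
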